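# Circumscribed simplices and the stability of the reverse isoperimetric inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex body whose affinely minimised isoperimetric ratio is at least $e^{-\varepsilon}$ times that of the simplex is shown to lie in a simplex of at most $e^{\varepsilon+O(\varepsilon^2)}$ times its volume. The implied constant is independent of the dimension provided that $\varepsilon$ is bounded by a number smaller than $\frac12\log(2\pi/e)$, and this threshold is exact. The order of growth beyond the threshold is also found. The same results hold for symmetric bodies and parallelepipeds, with threshold $\frac12\log(\pi e/6)$.

## §0. Introduction.

For a convex body $C$ in $\mathbb R^n$, $n\ge2$, put
$$\mathrm{ir}(C)=\inf\frac{|\partial\widetilde C|^n}{|\widetilde C|^{n-1}},$$
the infimum being over the affine images $\widetilde C$ of $C$. Ball [B] proved that this ratio is largest for the regular simplex $T$ and, among symmetric bodies, for the cube $Q$. Barthe [Ba] showed that their affine images are the only extremal bodies. It is natural to ask how close to one of these a nearly extremal body must be.

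The best previous answers appear to be those of Böröczky and Hug [B-H] and Böröczky, Fodor and Hug [B-F-H]. Suppose that $\mathrm{ir}(C)\ge e^{-\varepsilon}\mathrm{ir}(T)$ with $\varepsilon$ small. By [B-H], the relative volume of the symmetric difference between $C$ and some simplex is at most $(n^{250n}\varepsilon)^{1/4}$, and the logarithm of the Banach–Mazur distance from $C$ to $T$ is at most $(n^{250n}\varepsilon)^{1/\max(4,n)}$. For the cube, [B-F-H] gives $(n^{An^3}\varepsilon)^{1/3}$ and $(n^{An^3}\varepsilon)^{1/n}$. Examples in these papers show that the exponents cannot exceed $1$ and $1/(n-1)$, values which they reach only in the plane.

The theorems below reach both exponents for every $n$, with constants independent of $n$. Throughout, $A$ denotes an absolute constant whose value may change from line to line.

**Theorem 1.** Let $C$ be a convex body in $\mathbb R^n$ with $\mathrm{ir}(C)\ge e^{-\varepsilon}\mathrm{ir}(T)$, where $\varepsilon>0$. Let $S$ be a simplex of least volume containing $C$, and put $\kappa=\frac12\log(2\pi/e)$.

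a) For every $\varepsilon$,
$$\log\frac{|S|}{|C|}\le\varepsilon+A\varepsilon\log\Big(1+\frac n\varepsilon\Big).$$

b) If $\varepsilon\le\varepsilon_0<\kappa$ then, with $A(\varepsilon_0)$ depending only on $\varepsilon_0$,
$$\log\frac{|S|}{|C|}\le\varepsilon+A(\varepsilon_0)\,\varepsilon^2 .$$

c) $C$ lies between some simplex and a homothetic copy of ratio $1-A\varepsilon^{1/(n-1)}$, whenever this number is positive.

**Theorem 2.** For symmetric bodies $C$ with $\mathrm{ir}(C)\ge e^{-\varepsilon}\mathrm{ir}(Q)$, statements a), b) and c) hold with parallelepipeds in place of simplices and with $\kappa=\frac12\log(\pi e/6)$.

In particular the symmetric difference distance is at most $A\varepsilon$. Part a) is informative even when the surface area, rather than its $n$th power, is within a fixed small percentage of the extreme value.

The appendix shows that, in both theorems, the coefficient $1$ of $\varepsilon$ in b) is best possible, that $\kappa$ cannot be increased, and that the order $\varepsilon\log(n/\varepsilon)$ in a) is attained. The proof of b) uses compactness and gives no explicit value for $A(\varepsilon_0)$.

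Section 1 reduces the theorems to a volume estimate. Section 2 shows that the contact points of a nearly extremal body fall into tight groups. As in [B-H] and [B-F-H], the starting point is Barthe's transportation proof of the Brascamp–Lieb inequality. Here it is combined with Talagrand's inequality and a Hermite expansion, which removes the dependence on dimension. Section 3 constructs the simplices and Section 4 locates the threshold.

Ball's theorems have been strengthened in another direction by the projection inequalities of [Z] and [L-H]. Dimension-free stability for the Vaaler and Meyer–Pajor section theorems is proved in [T-T].

## §1. Reduction to a volume estimate.

The two theorems are proved together. Put $M=T$ in the *general case*, and $M=Q$ in the *symmetric case*, where $C=-C$. Take $M$ to be circumscribed about the unit ball $B_2^n$. By Petty's theorem [P], a body with isotropic surface area measure attains the infimum defining $\mathrm{ir}$. Hence $\mathrm{ir}(M)=n^n|M|$.

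It may be assumed that $B_2^n$ is the ellipsoid of maximal volume in $C$. Then $|\partial C|\le n|C|$, so
$$e^{-\varepsilon}n^n|M|\le\frac{|\partial C|^n}{|C|^{n-1}}\le n^{n-1}|\partial C|\le n^n|C|.\tag{1}$$
This is the only use made of the hypothesis.

John's theorem [J] provides unit vectors $u_i\in\partial C$ and numbers $c_i>0$ with $\sum c_iu_i\otimes u_i=I_n$ and, in the general case, $\sum c_iu_i=0$. Thus $C$ lies in the polytope $K$ given by $\langle x,u_i\rangle\le1$ for all $i$, or by $|\langle x,u_i\rangle|\le1$ in the symmetric case.

In the symmetric case put $N=n$, $v_i=u_i$, $d_i=c_i$ and $f=\frac12\mathbf 1_{(-1,1)}$. In the general case, following [B], put
$$N=n+1,\qquad v_i=\sqrt{\tfrac nN}\Big(-u_i,\tfrac1{\sqrt n}\Big),\qquad d_i=\tfrac Nnc_i,\qquad f(t)=e^{-t}\mathbf 1_{t>0};$$
here $z=\sum d_iv_i=(0,\sqrt N)$ satisfies $\langle z,v_i\rangle=1$ for all $i$. In both cases the $v_i$ are unit vectors and, as computed in [B],
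$$\sum d_iv_i\otimes v_i=I_N,\qquad \int_{\mathbb R^N}\prod_i f(\langle x,v_i\rangle)^{d_i}dx=\frac{|K|}{|M|}.\tag{2}$$

Such a family $(v_i,d_i)$ will be called a *system*. Neither $K$ nor (2) changes if a vector is listed twice with its $d_i$ shared between the copies or, in the symmetric case, if signs are changed. Define $\delta$ and $\omega$ by
$$|K|=e^{-\delta}|M|,\qquad \min\{|S|: S\supset K\text{ an affine image of }M\}=e^{\omega}|M|.$$
By (1), $\delta\le\varepsilon$ and the quantity in Theorems 1 and 2 is at most $\varepsilon+\omega$. So parts a) and b) follow from the next statement.

**Theorem 3.** For every system:

a) $\omega\le A\delta\log(1+n/\delta)$, the right side being read as $0$ if $\delta=0$;

b) $\omega\le A(\varepsilon_0)\delta^2$ if $\delta\le\varepsilon_0<\kappa$.

Call a non-negative sequence $(\lambda_i)$ a *weight* if $\sum\lambda_i=N$ in the symmetric case, or $\sum\lambda_iv_i=z$ in the general case. The weights form a convex set containing $(d_i)$. Call $w_1,\dots,w_N$ *admissible* if $w_\alpha=\sum_i\beta_{\alpha i}v_i$, where $\beta_{\alpha i}\ge0$ and $\sum_\alpha\beta_{\alpha i}\le\lambda_i$ for some weight $\lambda$.

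**Lemma 4.** If $(w_\alpha)$ is admissible then $e^{-\omega}\ge|\det(w_\alpha)|$.

**Proof.** Assume that the $w_\alpha$ form a basis. In the symmetric case $K$ lies in the parallelepiped $|\langle x,w_\alpha\rangle|\le\sum_i\beta_{\alpha i}$. The right sides have sum at most $N$, and hence product at most $1$.

In the general case $y=z-\sum w_\alpha$ is a non-negative combination of the $v_i$. Since $\langle y,z\rangle\ge0$ and $\langle w_\alpha,z\rangle>0$, some coordinate of $y$ in the basis $(w_\alpha)$ is non-negative. Adding $y$ to the corresponding $w_\alpha$ does not decrease $|\det(w_\alpha)|$, so assume that $\sum w_\alpha=z$. Let $\Gamma$ be the cone on which all $\langle x,w_\alpha\rangle\ge0$. Then $S=\{x:(x,\sqrt n)\in\Gamma\}$ is a simplex containing $K$, and integration over the cross-sections, as for (2), gives
$$\frac{|S|}{|T|}=\int_\Gamma e^{-\langle x,z\rangle}dx=\frac1{|\det(w_\alpha)|}.\qquad\square$$

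## §2. Grouping the contact points.

For sequences $a=(a_i)$, $b=(b_i)$ write $\int a=\sum d_ia_i$, $(a,b)=\int ab$ and $\|a\|^2=(a,a)$. Products and functions of sequences are taken coordinatewise.

Identify $x\in\mathbb R^N$ with the sequence $x_i=\langle x,v_i\rangle$. This embeds $\mathbb R^N$ isometrically as a subspace $H$, on which $\|x\|_\infty\le\|x\|$. Put $\rho_{ij}=\langle v_i,v_j\rangle$ and
$$(P_kb)_i=\sum_jd_j\rho_{ij}^kb_j\qquad(k\ge1).$$
Then $P=P_1$ is the orthogonal projection onto $H$; write $P^\perp=I-P$. Schur's product theorem, applied to $P$ and $P^\perp$, gives $0\le P_k\le I$.

Let $G$ be a standard Gaussian vector in $\mathbb R^N$. For a function $g$ on $\mathbb R$, $\mathbb Eg$ denotes its Gaussian mean and $\hat g_k$ its coefficients in the orthonormal Hermite basis $(h_k)$. Recall that
$$\mathbb E\,g(G_i)h_k(G_j)=\hat g_k\rho_{ij}^k,\tag{3}$$
and that the $L_4$ and $L_2$ norms of Gaussian polynomials of degree at most $3$ are equivalent up to an absolute constant [Ja].

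Let $\tau$ be the increasing map carrying Gaussian measure to the density $f$. With $\Phi$ the Gaussian distribution function, $\tau=2\Phi-1$ in the symmetric case, and $\tau$ is then $1$-Lipschitz. In the general case $\tau=-\log(1-\Phi)$. Here $0<\tau''<1$, since $\tau''=\tau'(\tau'-y)$, while $\tau'(y)$ and $1-\tau''(y)$ are the mean and variance of a Gaussian conditioned to exceed $y$. Integration gives $\tau'^2\le2\tau$, so $\sqrt\tau$ is $1$-Lipschitz. In both cases $|\tau''|\le1$.

For a positive sequence $t$ and a space $E$ of sequences with orthonormal basis $(b_j)$, let $\det_Et$ be the determinant of the form $b\mapsto\int tb^2$ on $E$. The determinant inequality of Ball and Barthe [Ba] reads
$$\log\det\nolimits_Et\ge\int\Big(\sum_jb_j^2\Big)\log t.\tag{4}$$
(Choose a basis which diagonalises the form and apply Jensen's inequality.) For $E=H$, $\sum b_j^2\equiv1$.

Let $\Omega=\{x\in H:f(x_i)>0\text{ for all }i\}$. Barthe's map $\Psi(x)=P\tau^{-1}(x)$ has positive definite derivative on this convex set, so it is injective. For $y=\Psi(x)$ define
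$$\zeta=\tau^{-1}(x)-y,\qquad t=\frac1{\tau'(y+\zeta)},\qquad B=\log\det\nolimits_Ht-\int\log t .$$
Then $\zeta\in H^\perp$, $\tau(y+\zeta)\in H$ and $B\ge0$. The Jacobian of $\Psi$ is $\det_Ht$, and $f(x_i)=t_i\Phi'(y_i+\zeta_i)$. So if $X$ has the log-concave density $e^\delta\prod f(x_i)^{d_i}$, the density of $\Psi(X)$ with respect to Gaussian measure is
$$\exp\big(\delta-\tfrac12\|\zeta\|^2-B\big)\,\mathbf 1_{\Psi(\Omega)}.\tag{5}$$
This will be combined with Talagrand's inequality [T].

**Lemma 5.** If $Y$ has density $g$ with respect to standard Gaussian measure, then $Y$ and $G$ can be coupled so that $\mathbb E|Y-G|^2\le2\,\mathbb E\log g(Y)$. $\square$

Put $p=2$ in the general case and $p=3$ in the symmetric case, and let
$$\Delta=\sum_{i,j}d_id_j\rho_{ij}^2(1-\rho_{ij}^{p-1})=N-\sum_{i,j}d_id_j\rho_{ij}^{p+1}.$$

**Proposition 6.** $\Delta\le A\delta$.

**Proof.** Couple $\Psi(X)$ with $G$ by Lemma 5, and let $e_i$ be the $L_2$ norm of $\tau^{-1}(X_i)-G_i$. By (5),
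$$\sum d_ie_i^2=\mathbb E\|\zeta\|^2+\mathbb E|\Psi(X)-G|^2\le2\delta .$$
Next,
$$\|X_i-\tau(G_i)\|_{L_{4/3}}\le Ae_i(1+e_i).$$
This is clear in the symmetric case. In the general case $\sqrt{X_i}-\sqrt{\tau(G_i)}$ has $L_2$ norm at most $e_i$, so $\mathbb EX_i\le(1+e_i)^2$. Since the $L_2$ and $L_1$ norms of log-concave variables are equivalent [Bo], $\sqrt{X_i}+\sqrt{\tau(G_i)}$ has $L_4$ norm at most $A(1+e_i)$. Hölder's inequality now gives the estimate.

Let $\xi=P^\perp h_p(G)$. By (3), $\mathbb E(\xi,g(G))=\hat g_p\Delta$ for every $g$; in particular $\mathbb E\|\xi\|^2=\Delta$. Also $\|\xi_i\|_{L_2}\le2$, because $\mathbb E(Ph_p(G))_i^2=(P_pv_i,v_i)\le1$. Since $(\xi,X)=0$,
$$|\hat\tau_p|\Delta=|\mathbb E(\xi,\tau(G)-X)|\le A\sum d_i\|\xi_i\|_{L_2}\,e_i(1+e_i)\le A(\sqrt{\Delta\delta}+\delta).$$
Finally $\sqrt{p!}\,\hat\tau_p=\mathbb E\tau^{(p)}\neq0$: it is positive in the general case and equals $-2\int_{\mathbb R}(\Phi'')^2$ in the symmetric case. $\square$

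Given a partition of the indices into $N+q$ non-empty classes $E_\alpha$, put
$$m_\alpha=\sum_{E_\alpha}d_i,\qquad w_\alpha=m_\alpha\bar v_\alpha=\sum_{E_\alpha}d_iv_i,\qquad s_\alpha=\sum_{E_\alpha}d_i|v_i-\bar v_\alpha|^2=m_\alpha(1-|\bar v_\alpha|^2).$$
Call $s=\sum s_\alpha\le N$ the *spread*. By (2),
$$\sum m_\alpha\bar v_\alpha\otimes\bar v_\alpha=I_N-\Sigma,\qquad\Sigma\ge0,\quad\operatorname{tr}\Sigma=s.\tag{6}$$
Thus $m_\alpha|\bar v_\alpha|^2\le1$. Since $\sum m_\alpha=N$, it follows that
$$m_\alpha\le1+s_\alpha,\qquad\sum|m_\alpha-1|\le q+2s.\tag{7}$$
Write $\operatorname{vol}$ for the volume of the parallelepiped spanned by a family of vectors. As $|\bar v_\alpha|\le1$, for every set $J$ of classes
$$\operatorname{vol}(w_\alpha)_{\alpha\in J}\ge\big(\operatorname{vol}(\sqrt{m_\alpha}\,\bar v_\alpha)_{\alpha\in J}\big)^2.\tag{8}$$
Any $N$ of the $w_\alpha$ are admissible. In particular, if $q=0$,
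$$e^{-\omega}\ge|\det(w_\alpha)|\ge\det(I_N-\Sigma)\ge1-s.\tag{9}$$

**Lemma 7.** After sign changes in the symmetric case, there is a partition into $N$ classes with $s\le A\delta$.

**Proof.** Choose a random set $J$ of $N$ indices with probability $\det(\sqrt{d_j}\,v_j)_{j\in J}^2$. For this determinantal measure (see [L]), $j\in J$ with probability $d_j$, and distinct $i,j$ both lie in $J$ with probability $d_id_j(1-\rho_{ij}^2)$. So $V=\sum_Jv_j\otimes v_j$ satisfies
$$\mathbb E\|V-I_N\|_{HS}^2=\sum d_id_j\rho_{ij}^2(1-\rho_{ij}^2)\le2\Delta .$$
Let $a_i=\frac12\min_{j\in J}(1-\rho_{ij}^{p-1})\in[0,1]$ and $b_i=\sum_{j\in J}\rho_{ij}^2=\langle Vv_i,v_i\rangle$. From $2a_i(1-b_i)\le a_i+(1-b_i)^2$ it follows that
$$a_i\le2a_ib_i+(1-b_i)^2\le\sum_{j\in J}\rho_{ij}^2(1-\rho_{ij}^{p-1})+|(V-I_N)v_i|^2 .$$
Hence $\int a\le3\Delta$ for some $J$. Assign each $i$ to a $j\in J$ attaining the minimum, and each member of $J$ to itself. In the symmetric case choose the sign of $v_i$ so that $\rho_{ij}\ge0$. Then $|v_i-v_j|^2\le4a_i$, so $s\le12\Delta$. $\square$

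## §3. Construction of the simplices.

If the spread is large, the vectors $w_\alpha$ may nearly fail to span. The next lemma supplies the missing directions. It is a determinant version of the sparsification theorem of [B-S-S]; the idea of thinning by perturbations which respect linear constraints comes from [R-R] and [L-W-Z].

**Lemma 8.** Let $\pi$ be the orthogonal projection onto a $k$-dimensional subspace $F$ of $\mathbb R^N$. There are a weight $\lambda$ and a set $J$ of $k$ indices with $\operatorname{vol}(\lambda_i\pi v_i)_{i\in J}\ge(k/AN)^k$.

**Proof.** For a weight $\lambda$ let $\Lambda=\sum\lambda_i\pi v_i\otimes\pi v_i$, acting on $F$. Start with $\lambda=d$, for which $\det\Lambda=1$.

Suppose that $\Lambda$ is invertible and that $\lambda$ has exactly $m>16N$ non-zero terms. The operators $D_i=\lambda_i\Lambda^{-1/2}\pi v_i\otimes\Lambda^{-1/2}\pi v_i$ have total trace $k$. So $m'\ge m/2$ of these $m$ indices satisfy $\|D_i\|_{HS}=\operatorname{tr}D_i\le2k/m$.

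Consider the vectors $y\in\mathbb R^{m'}$, supported on these indices, for which $\sum y_i\operatorname{tr}D_i=0$ and $(\lambda_i(1+y_i))$ satisfies the linear equations defining a weight. They form a subspace of codimension at most $N+1\le m'/2$. Let $\Pi$ be the orthogonal projection onto it. Summing over the columns $y$ of $\Pi$,
$$\sum_y\Big\|\sum_iy_iD_i\Big\|_{HS}^2\le m'\Big(\frac{2k}m\Big)^2,\qquad\sum_y\|y\|_\infty^2\ge\sum_j\Pi_{jj}^2\ge\frac{m'}4 .$$
So a multiple of some column has $\|y\|_\infty=1$, a coordinate equal to $-1$, and $\|\sum y_iD_i\|_{HS}\le4k/m\le\frac14$. The weight $(\lambda_i(1+y_i))$ has smaller support. Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac14$, passing to it lowers $\log\det\Lambda$ by at most $16k^2/m^2$.

Repetition leads to a weight with at most $16N$ non-zero terms and $\det\Lambda\ge e^{-k}$. By the Cauchy–Binet formula, some $J$ has
$$\prod_J\lambda_i\cdot\operatorname{vol}(\pi v_i)_J^2\ge e^{-k}\binom{16N}k^{-1}.$$
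This suffices, because $\operatorname{vol}(\pi v_i)_J\le1$. $\square$

**Proof of Theorem 3 a).** Take the partition of Lemma 7. The function $x\log(1+N/x)$ is increasing and concave, so it is enough to show that $\omega\le As\log(1+N/s)$. For $s\le\frac12$ this follows from (9).

Otherwise let $k=\min(N,\lceil2s\rceil)$, so that $s\le k\le4s$. The $N-k$ smallest eigenvalues of $\Sigma$ are at most $\frac12$, so the corresponding eigenvalues of $I_N-\Sigma$ have product at least $e^{-2s}$. By (6), the Cauchy–Binet formula and (8), some $N-k$ of the $w_\alpha$ span a volume at least $e^{-2s}\binom Nk^{-1}$.

Apply Lemma 8 to their orthogonal complement. The $N-k$ vectors $(1-\frac kN)w_\alpha$ together with the $k$ vectors $\frac kN\lambda_iv_i$ are admissible, and their determinant is at least $(k/AN)^{3k}$ in absolute value. By Lemma 4, $\omega\le3k\log(AN/k)$, as required. $\square$

**Proof of part c) of Theorems 1 and 2.** It may be assumed that $\varepsilon$ is smaller than an absolute constant. Take the partition of Lemma 7 and let $\bar u_\alpha$ be the weighted mean of the $u_i$ over $E_\alpha$. The body $S$ which Lemma 4 constructs from the $w_\alpha$ is given by $\langle x,\bar u_\alpha\rangle\le1$, or by $|\langle x,\bar u_\alpha\rangle|\le1$. By (1), (9) and $|\partial S|\le n|S|$,
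$$|\partial C|\ge(1-A\varepsilon)|\partial S|.$$

By (6) and (7) the Gram matrix of the $\bar v_\alpha$ is $I_N+O(s)$. Hence distinct outer unit normals $\nu_F$ of facets of $S$ have inner product at most $\frac12$. The facet areas are proportional to $|\bar u_\alpha|$ in the symmetric case, and to $m_\alpha|\bar u_\alpha|$ in the general case, because $\sum m_\alpha\bar u_\alpha=0$. So each is at least $|\partial S|/4n$.

Move the origin to the centroid of $S$. Let $u$ be a unit vector and $x$ a vertex of $S$ maximising $\langle x,u\rangle$. Suppose that $\langle\cdot,u\rangle\le(1-r)\langle x,u\rangle$ on $C$, where $0<r\le1$, and let $W$ be the opposite closed half-space. Cutting $W$ away from $S$ shows that
$$|\partial S|-|\partial C|\ge\sum_F|F\cap W|\,(1-\langle\nu_F,u\rangle).$$
Some facet $F$ through $x$ has $\langle\nu_F,u\rangle\le\sqrt3/2$. Its centroid lies in $-S$, so the centroid of $(1-\frac r2)x+\frac r2F\subset F$ lies in $W$. A half-space containing the centroid of a convex body contains at least $1/e$ of its volume [G]. Therefore $|F\cap W|\ge e^{-1}(r/2)^{n-1}|F|$. This gives $(r/2)^{n-1}\le An\varepsilon$, and so $r\le A\varepsilon^{1/(n-1)}$. Since $u$ was arbitrary, c) follows. $\square$

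For small $\delta$, (9) gives $\omega\le A\delta$. This estimate can be used to improve itself.

**Proposition 9.** If $\delta$ is smaller than an absolute constant, then (after sign changes in the symmetric case) there is a partition into $N$ classes whose radii $r_\alpha=\max_{E_\alpha}|v_i-\bar v_\alpha|$ satisfy $\sum r_\alpha\le A\delta$. Consequently $\omega\le A\delta^2$.

**Proof.** Choose the partition, and in the symmetric case the signs, to minimise the spread. Then $s\le A\delta$, and each $v_i$ is at least as close to its own mean as to any other mean (or its negative, in the symmetric case). In this proof $o(1)$ refers to $\delta\to0$, uniformly over all systems and indices.

Put $e_\alpha=w_\alpha$ in the general case and $e_\alpha=\bar v_\alpha$ in the symmetric case. The Gram matrix of the $e_\alpha$ is $I_N+O(s)$ in operator norm, and $|\det(e_\alpha)|\ge1-s$ by (9), since $\prod m_\alpha\le1$. Let $Z$ be the random vector for which the $Z_\alpha=\langle Z,e_\alpha\rangle$ are independent with density $f$. On $\Omega$ its density is $|\det(e_\alpha)|\prod f(x_i)^{d_i}$, so
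$$\mathbb P(Z\notin\Omega)\le A\delta.\tag{10}$$

The first step is to show that $r_\alpha=o(1)$. Write $v_i=\sum\beta_\alpha e_\alpha$. Then $\sum\beta_\alpha^2=1+o(1)$. In the general case $\sum\beta_\alpha m_\alpha=\langle v_i,z\rangle=1$, so $\sum\beta_\alpha=1+o(1)$ by (7). Thus the mean and variance of the log-concave variable $\langle Z,v_i\rangle=\sum\beta_\alpha Z_\alpha$ tend to those of $f$.

Such variables have uniformly exponential tails [Bo]. So along subsequences they converge, with all moments, to log-concave limits, and by (10) a limit is carried by the support of $f$. This forces it to have density $f$. Indeed, a log-concave tail function on $[0,\infty)$ with mean $1$ crosses $e^{-t}$ at most once, so it gives variance $1$ only if it equals $e^{-t}$. An even log-concave law on $[-1,1]$ is a mixture of centred uniform laws, so it has variance $\frac13$ only if it is uniform on $[-1,1]$.

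The cumulant of $f$ of order $p+1$ is non-zero, and comparison of cumulants gives $\sum\beta_\alpha^{p+1}=1+o(1)$. Hence $\max\beta_\alpha^{p-1}=1+o(1)$. So $v_i$ is within $o(1)$ of a mean (up to sign in the symmetric case), and therefore of its own mean.

Now fix $\alpha$ with $r_\alpha>0$, and choose $i\in E_\alpha$ so that $y=v_i-\bar v_\alpha$ has length $r_\alpha$. Write $y=\sum\gamma_{\alpha'}e_{\alpha'}$. Since $|v_i|=1$ and $0\le1-|\bar v_\alpha|^2\le r_\alpha^2$, one has $|\langle y,\bar v_\alpha\rangle|\le r_\alpha^2$, whence $\gamma_\alpha=o(r_\alpha)$. In the general case, also, $\sum\gamma_{\alpha'}m_{\alpha'}=\langle y,z\rangle=0$.

It follows that $R_\alpha=\sum_{\alpha'\ne\alpha}\gamma_{\alpha'}Z_{\alpha'}$ has mean $o(r_\alpha)$ and variance comparable to $r_\alpha^2$. It is log-concave, so by equivalence of moments $\mathbb P(R_\alpha\le-2cr_\alpha)\ge c$ for an absolute $c\in(0,1)$. It is also independent of $Z_\alpha$. Let $t_0$ be the left endpoint of the support of $f$. On the event
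$$\mathcal E_\alpha=\{Z_\alpha\le t_0+cr_\alpha,\ R_\alpha\le-2cr_\alpha\}$$
one has $\langle Z,v_i\rangle\le t_0-cr_\alpha+o(r_\alpha)$, so that $Z\notin\Omega$. Moreover
$$r_\alpha/A\le\mathbb P(\mathcal E_\alpha)\le r_\alpha,\qquad\mathbb P(\mathcal E_\alpha\cap\mathcal E_{\alpha'})\le r_\alpha r_{\alpha'}\quad(\alpha\neq\alpha').$$
With $r=\sum r_\alpha$, the Cauchy–Schwarz inequality gives $\mathbb P(\bigcup\mathcal E_\alpha)\ge r/(A(1+r))$. By (10), $r\le A\delta$. Finally $s\le\sum m_\alpha r_\alpha^2\le A\delta^2$, and (9) applies. $\square$

## §4. The threshold.

In view of Proposition 9, Theorem 3 b) will follow once it is shown that $\omega$ is bounded over all systems with $\delta\le\varepsilon_0<\kappa$. This is the content of Lemmas 10 and 12, which concern a sequence of systems; the index of the sequence is suppressed.

**Lemma 10.** Suppose that $\delta$ is bounded and $\omega\to\infty$. After passing to a subsequence, repeating vectors and (in the symmetric case) changing signs, there are sequences $a$ with $\|a\|=1$ and $\|a\|_\infty\to0$ such that either

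(I) $Pa=0$ and $(P_ka,a)\to1$ for each $k\ge2$, or

(II) $\|Pa\|\to1$ and $(P_ka,a)\to0$ for each $k\ge2$.

**Proof.** For a partition, let $R$ be the orthogonal projection onto the sequences which are constant on classes. For $x\in H$, $\|Rx\|^2=\langle(I_N-\Sigma)x,x\rangle$. If $q$ and $s$ are bounded then, for fixed $k\ge2$,
$$(P_ka,a)-\|Ra\|^2=O(\|a\|_\infty^2).\tag{11}$$
To see this, note that $\sum_{i,j\in E_\alpha}d_id_j(1-\rho_{ij})=m_\alpha s_\alpha$. Hence
$$\sum_\alpha\sum_{i,j\in E_\alpha}d_id_j\Big|\rho_{ij}^k-\frac1{m_\alpha}\Big|\le\sum_\alpha m_\alpha\big(ks_\alpha+|m_\alpha-1|\big),$$
which is bounded by (7). Since $\sum_{i,j} d_id_j\rho_{ij}^2=N=\sum m_\alpha$, the case $k=2$ also bounds the sum of $d_id_j\rho_{ij}^2$ over pairs in different classes. This proves (11).

Start with the partition of Lemma 7. Suppose that, along a subsequence, there are $\eta\to0$ and unit vectors $x\in H$ with $\|Rx\|\le\eta$ and $\|x\mathbf 1_{|x|>\eta}\|\le\eta$. Then $x\mathbf 1_{|x|\le\eta}$, normalised, satisfies (II) by (11). So assume that, for a fixed $\eta>0$, every unit $x\in H$ satisfies
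$$\|Rx\|>\eta\quad\text{or}\quad\|x\mathbf 1_{|x|>\eta}\|>\eta.\tag{12}$$

A bounded number of classes will now be added so as to make $I_N-\Sigma$ uniformly invertible. Let $\pi$ be the spectral projection of $\Sigma$ for the eigenvalues at least $\frac12$; its rank is at most $2s$. The set $E=\{i:|\pi v_i|>\eta/2\}$ has mass $d(E)=\sum_Ed_i\le8s/\eta^2$. Fix $0<\gamma\le\eta/4$ so small that $5\gamma\sqrt{d(E)}\le\eta/2$ throughout the sequence. Divide $E$ into a bounded number of cells, on each of which $\pi v_i$ varies by at most $\gamma$.

List each $i\in E$ twice. One copy, of mass $(1-\gamma/2)d_i$, stays in its old class. The other, of mass $\gamma d_i/2$, joins a new class corresponding to its cell. The new partition has bounded $q$, and spread at most $s+d(E)$. Let $R'$ be its projection and $x\in H$ a unit vector.

If $\|Rx\|>\gamma$, the old classes give
$$\|R'x\|\ge\|R(x-\tfrac\gamma2x\mathbf 1_E)\|\ge\gamma/2.$$
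If $\|Rx\|\le\gamma$, then $|x-\pi x|\le2\gamma$. So $|x_i|\le\eta$ off $E$, and $\|x\mathbf 1_E\|>\eta$ by (12). Since $x_i$ varies by at most $5\gamma$ on each cell, the new classes give $\|R'x\|\ge\sqrt{\gamma/2}\cdot\eta/2$.

From now on use the new partition. The eigenvalues of $I_N-\Sigma$ are bounded below and $\operatorname{tr}\Sigma$ is bounded, so $\det(I_N-\Sigma)$ is bounded below. On the other hand $\omega\to\infty$, so by (8) and Lemma 4 the $N\times N$ minors of the matrix $(\sqrt{m_\alpha}\bar v_\alpha)$ tend to $0$ uniformly. Thus $q\ge1$ eventually.

Let $\Pi$ be the orthogonal projection of $\mathbb R^{N+q}$ onto the kernel of this matrix. Complementary minors of an orthogonal matrix agree up to sign. So the principal $q\times q$ minors of $\Pi$ are the squares of the minors just mentioned, divided by $\det(I_N-\Sigma)$, and they too tend to $0$ uniformly.

If every unit vector of the kernel had a coordinate of size at least $c$, one could choose $q$ columns of $\Pi$ successively, each at distance at least $c$ from the span of the previous ones. This would give a principal minor at least $c^{2q}$. Hence the kernel contains unit vectors $\beta$ with $\|\beta\|_\infty\to0$.

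Put $a=\beta_\alpha/\sqrt{m_\alpha}$ on $E_\alpha$. Then $\|a\|=1$, $Ra=a$ and $Pa=0$. By (7), only boundedly many classes have $m_\alpha<\frac12$. Replace $a$ by $0$ on these. The change tends to $0$ in norm, and now $\|a\|_\infty\to0$, so $(P_ka,a)\to1$ by (11). Since $\|Pa\|_\infty\le\|Pa\|\to0$, the normalisation of $P^\perp a$ satisfies (I). $\square$

Case (I) will be treated with Chatterjee's second order Poincaré inequality [C, Theorem 2.2].

**Lemma 11.** Let $V$ be a non-constant $C^2$ function of $G$ with finite fourth moment. The total variation distance from $V$ to the normal law with the same mean and variance is at most
$$\frac{2\sqrt5}{\operatorname{Var}V}\big(\mathbb E|\nabla V|^4\big)^{1/4}\big(\mathbb E\|\nabla^2V\|_{op}^4\big)^{1/4}.\qquad\square$$

**Lemma 12.** Suppose that $\delta$ is bounded. Then (I) implies $\liminf\delta\ge\kappa$, and (II) is impossible.

**Proof.** Let $\sigma^2$ be the variance of $f$, and put $\mu=\mathbb E\tau'=\hat\tau_1$ and $\ell=-\log\tau'$. From $\tau'=\Phi'/f(\tau)$ one finds, in both cases,
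$$\kappa=\log\sigma+\mathbb E\ell,\qquad\ell(y)\le1+\tfrac12y^2,\qquad\mathbb E(1/\tau')=\infty .$$
Since $|\tau''|\le1$, truncating $\tau'$, $1/\tau'$ or $\ell$ from above gives a Lipschitz function, and $\tau'(y)\le1+|y|$.

Evaluate $\zeta$, $t$ and $B$ at $y=G$, and put $U=G+\zeta$. Fix $L>0$ and let $\mathcal G$ be the event that $G\in\Psi(\Omega)$ and $\|\zeta\|\le L$. Integration of (5) gives
$$e^{-\delta}\le e^{-L^2/2}+\mathbb E\big[e^{-\|\zeta\|^2/2-B}\,\mathbf 1_{\mathcal G}\big].\tag{13}$$
All estimates below are made on $\mathcal G$, and $o(1)$ and $O(1)$ are meant in probability. This suffices because the integrand in (13) is at most $1$.

Let $g$ be Lipschitz. Then $\|a\,g(U)-a\,g(G)\|=o(1)$, since $\|a\|_\infty\to0$. By (3),
$$\operatorname{Var}\int a^2g(G)\le\|a\|_\infty^2\,\mathbb Eg^2,\qquad\mathbb E\big\|P\big(a\,(g(G)-\mathbb Eg)\big)\big\|^2=\sum_{k\ge1}\hat g_k^2\,(P_{k+1}a,a),$$
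while the last expectation is $\sum_{k\ge1}\hat g_k^2$ if $P$ is omitted. Therefore
$$\int a^2g(U)=\mathbb Eg+o(1),\tag{14}$$
and, with errors measured in norm,
$$P^\perp(a\,g(U))=(\mathbb Eg)a+o(1)\ \text{ in case (I)},\qquad P(a\,g(U))=(\mathbb Eg)a+o(1)\ \text{ in case (II)}.\tag{15}$$

Put $\psi=1+|U|$, so that $\|\psi a\|=O(1)$. The commutator of $P$ with multiplication by $\psi$ has squared Hilbert–Schmidt norm
$$\sum d_id_j\rho_{ij}^2(\psi_i-\psi_j)^2\le2\sum d_id_j\rho_{ij}^2(|G_i|-|G_j|)^2+8L^2 .$$
The first term on the right has mean at most $4\Delta$, which is bounded by Proposition 6. Hence
$$\|\psi b\|=O(1)\quad\text{implies}\quad\|\psi Pb\|=O(1).\tag{16}$$

*Case (I).* Let $V=(a,\tau(G))$. Since $\tau(U)\in H$ and $\zeta\in H^\perp$, Taylor's formula and (15) give
$$0=(a,\tau(U))=V+(a\tau'(G),\zeta)+o(1)=V+\mu(a,\zeta)+o(1).$$
So $\|\zeta\|\ge|V|/\mu-o(1)$.

Now $\mathbb EV=0$, because $\tau$ is odd in the symmetric case and the constants belong to $H$ in the general case. Also
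$$\operatorname{Var}V=\sum_{k\ge1}\hat\tau_k^2(P_ka,a)\to\sigma^2-\mu^2>0.$$
The gradient $P(a\tau'(G))$ has fourth moment at most $\mathbb E\tau'^4$, and the Hessian $\sum d_ia_i\tau''(G_i)v_i\otimes v_i$ has norm at most $\|a\|_\infty$. By Lemma 11, $V$ is asymptotically normal, so
$$\mathbb Ee^{-V^2/2\mu^2}\to\mu/\sigma.\tag{17}$$

To estimate $B$, take $g=\min(\tau',L)$, $b=a\,g(U)$ and $\theta=P^\perp b/\|P^\perp b\|$. For $E=H+\mathbb R\theta$,
$$\det\nolimits_Et=\det\nolimits_Ht\cdot\min_{x\in H}\int t(\theta+x)^2\le\det\nolimits_Ht\cdot\frac{\int tb^2}{\|P^\perp b\|^2}.$$
So (4), applied to $E$, gives
$$B\ge\int\theta^2\min(\ell(U),L)+\log\frac{\|P^\perp b\|^2}{\int tb^2}.$$
By (14), $\int tb^2\le\int a^2g(U)=\mathbb Eg+o(1)$. By (15), $\|P^\perp b\|=\mathbb Eg+o(1)$ and $\|\theta-a\|=o(1)$. By (16), $\|\psi\theta\|=O(1)$, and hence $\int|\theta^2-a^2|\psi=o(1)$. So $\theta$ may be replaced by $a$ in the first integral, and (14) yields
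$$B\ge\mathbb E\min(\ell,L)+\log\mathbb E\min(\tau',L)-o(1).$$
Insert this and (17) into (13), and then let $L\to\infty$:
$$\limsup e^{-\delta}\le\frac\mu\sigma\cdot\frac{e^{-\mathbb E\ell}}\mu=e^{-\kappa}.$$

*Case (II).* Let $\theta=Pa/\|Pa\|$ and $E=H\cap\theta^\perp$. For any $b\perp E$, the Cauchy–Schwarz inequality gives
$$\det\nolimits_Ht=\det\nolimits_Et\cdot\min_{x\in E}\int t(\theta+x)^2\ge\det\nolimits_Et\cdot\frac{(b,\theta)^2}{\int b^2\tau'(U)}.$$
Take $g=\min(1/\tau',L')$ and $b=a\,g(U)-b'$, where $b'$ is the projection of $a\,g(U)$ onto $E$. By (15) and (16), $\|b'\|=o(1)$ and $\|\psi b'\|=O(1)$, so $\int b'^2\tau'(U)=o(1)$. Since $g^2\tau'\le g$, it follows that $\int b^2\tau'(U)\le\mathbb Eg+o(1)$, while $(b,\theta)=\mathbb Eg+o(1)$. Using (4) for $E$, and $\|\theta\|_\infty\le1$,
$$B\ge\log\mathbb Eg-\int\theta^2\ell(U)-o(1)\ge\log\mathbb Eg-1-L^2-\int\theta^2G^2-o(1).$$
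The last integral has mean $1$, and $\mathbb Eg\to\infty$ as $L'\to\infty$. So $B\to\infty$ in probability on $\mathcal G$. By (13), $\limsup e^{-\delta}\le e^{-L^2/2}$ for every $L$, which contradicts the boundedness of $\delta$. $\square$

This completes the proof of Theorem 3, and with it those of Theorems 1 and 2.

## Appendix.

*The threshold and the logarithm.* For any system,
$$e^{-\omega}\le\max_{|J|=N}|\det(v_j)_{j\in J}|.\tag{18}$$
Indeed, by duality, a simplex or centred parallelepiped containing $K$ has volume $|M|/|\det(w_\alpha)|$, where $w_\alpha=\sum_i\beta_{\alpha i}v_i$ and $\sum_{\alpha,i}|\beta_{\alpha i}|\le N$. Multilinearity and the inequality of arithmetic and geometric means give (18).

Let $T_j$ be the regular simplex circumscribed about $B_2^j$. The two bodies below are polytopes of systems with equal $d_i$, in dimension $n=jk$. Their facets touch the ball and have equal areas, so by Petty's theorem $\mathrm{ir}(K)=e^{-\delta}\mathrm{ir}(M)$.

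In the general case take $K=T_j\times\dots\times T_j$, with $k\ge2$ factors. Stirling's formula gives $\log|T_j|=j-\kappa+O(1/j)$, so
$$\delta=(k-1)\kappa+O(k/j).$$
There are $N+k-1$ vectors $v_i$, in $k$ blocks of $j+1$. A basis omits one vector from each of $k-1$ blocks, and all bases are equivalent under symmetries. By the Cauchy–Binet formula, their common squared determinant is
$$\frac{(1+\frac{k-1}N)^N}{k(j+1)^{k-1}}\le\Big(\frac e{j+1}\Big)^{k-1}.$$
Hence $\omega\ge\frac{k-1}2\log\frac{j+1}e$.

In the symmetric case take the product of $k\ge1$ copies of $T_j\cap(-T_j)$. Each factor is the central section of $[-1,1]^{j+1}$ perpendicular to the diagonal, scaled by $\sqrt{j/(j+1)}$. By the local central limit theorem its volume is $2^j(\sqrt{6/\pi e}+o(1))$ as $j\to\infty$. So $\delta=k(\kappa+o(1))$, and the same count gives $\omega\ge\frac k2\log\frac{j+1}e$.

With the least permitted $k$ and $j\to\infty$, these examples have $\delta\to\kappa$ and $\omega\to\infty$. So $\kappa$ cannot be increased in b). For arbitrary $k$ and large $j$, they show that the order $\varepsilon\log(n/\varepsilon)$ in a) is attained.

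*The leading term.* Fix $n$; constants may now depend on it. Let $u$ be a unit facet normal of $M$ and $u'\perp u$ a unit vector. For small $r>0$ put
$$C=\{x\in M:\langle x,u\rangle+r|\langle x,u'\rangle|\le1\},$$
with $|\langle x,u\rangle|$ in place of $\langle x,u\rangle$ in the symmetric case. Then $|C|=(1-cr+O(r^2))|M|$ for some $c>0$. All facets are at distance $1+O(r^2)$ from the origin. So $|\partial C|=(1+O(r^2))n|C|$, and every affine image $S\supset C$ of $M$ has volume at least $(1-O(r^2))|M|$.

The operator $D=\sum|F|\,\nu_F\otimes\nu_F$, summed over the facets of $C$, is within $O(r)$ of a multiple of $I_n$. For positive definite $\Lambda$ of determinant $1$, therefore,
$$|\partial(\Lambda^{-1}C)|=\sum|F|\,|\Lambda\nu_F|\ge\operatorname{tr}\Lambda D\ge n(\det D)^{1/n}=(1-O(r^2))|\partial C|.$$
Thus $\mathrm{ir}(C)=e^{-\varepsilon}\mathrm{ir}(M)$ with $\varepsilon=cr+O(r^2)$, while $\log(|S|/|C|)\ge\varepsilon-O(\varepsilon^2)$. So the coefficient $1$ in b) is best possible in every dimension.
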